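\documentclass[twoside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,cite}
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\e}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Stable self-similar touchdown in a free boundary problem modeling MEMS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The touchdown singularity is studied for a damped clamped plate driven by the electrostatic field in the free domain between the plate and a rigid electrode. For every voltage and every aspect ratio, an open set of initial deflections is shown to touch down in finite time at a single point. The gap closes like $(T-t)^{1/3}$ in a region of width $(T-t)^{1/4}$ with a universal shape, and the final deflection has a singularity of order $|x-x_*|^{4/3}$. The shape is a non-constant solution to a fourth-order differential equation, previously observed numerically in the small gap model. Its existence and its nonlinear stability are both proved. The main tool is an indefinite Lyapunov functional obtained from a Riccati inequality.
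\end{abstract}
\maketitle

\section{Introduction}

In an electrostatically actuated microelectromechanical system (MEMS), a voltage pulls an elastic plate toward a rigid ground plate. The attraction grows as the gap narrows, and the two plates may collide. This event, called touchdown, is the working principle of some devices and the failure mode of others \cite{EGG10,LW17}. We describe here how it takes place when both the bending of the plate and the full electric field are taken into account.

Let $I:=(-1,1)$. When inertia is neglected, the deflection $u=u(t,x)>-1$ solves
\begin{align}
\partial_tu+\beta\partial_x^4u-\big(\tau+a\|\partial_xu\|_{L_2(I)}^2\big)\partial_x^2u&=-\lambda g(u)\ ,\quad t>0\ ,\ x\in I\ ,\label{ueq}\\
u(t,\pm1)=\partial_xu(t,\pm1)&=0\ ,\qquad u(0)=u^0\ .\label{ubc}
\end{align}
Here $\beta>0$ is the bending stiffness, $\tau\ge0$ and $a\ge0$ measure stretching, and $\lambda>0$ is proportional to the squared voltage. The electrostatic force is
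\[
g(u)(x):=\e^2|\partial_x\psi_u(x,u(x))|^2+|\partial_z\psi_u(x,u(x))|^2\ ,
\]
where $\e>0$ is the aspect ratio and the potential $\psi_u$ satisfies
\begin{equation}\label{psi}
\e^2\partial_x^2\psi_u+\partial_z^2\psi_u=0\ \text{ in }\Omega(u)\ ,\qquad \psi_u=\frac{1+z}{1+u(x)}\ \text{ on }\partial\Omega(u)\ ,
\end{equation}
with $\Omega(u):=\{(x,z)\in I\times\R:-1<z<u(x)\}$. We also allow $\e=0$. This is the \emph{small gap model}, in which $\psi_u=(1+z)/(1+u)$ and $g(u)=(1+u)^{-2}$.

Equation \eqref{ueq} is the gradient flow of $\mathcal E_m-\lambda\mathcal E_e$, where
\begin{align*}
\mathcal E_m(u)&:=\frac\beta2\|\partial_x^2u\|_{L_2(I)}^2+\frac\tau2\|\partial_xu\|_{L_2(I)}^2+\frac a4\|\partial_xu\|_{L_2(I)}^4\ ,\\
\mathcal E_e(u)&:=\int_{\Omega(u)}\big(\e^2|\partial_x\psi_u|^2+|\partial_z\psi_u|^2\big)\,\rd(x,z)\ .
\end{align*}
Lauren\c cot and Walker \cite{LW16} constructed stationary solutions with arbitrarily large electrostatic energy, and pointed out that the total energy is unbounded from below on account of possible touchdown. They studied the evolution problem in \cite{LW14}. For $k\ge2$, let $H_D^k(I)$ be the space of $v\in H^k(I)$ with $v(\pm1)=\partial_xv(\pm1)=0$. These two papers yield the following statement, see Section~\ref{sec:force}.

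\begin{proposition}\label{wp}
For $u^0\in H_D^4(I)$ with $u^0>-1$, problem \eqref{ueq}--\eqref{psi} has a unique maximal solution
\[
u\in C([0,T_m),H_D^4(I))\cap C^1([0,T_m),L_2(I))\ ,\qquad u>-1\ .
\]
If $u$ stays bounded in $H^2(I)$ and bounded away from $-1$, then $T_m=\infty$.
\end{proposition}

It is also shown in \cite{LW14}, for $a=0$, that $T_m<\infty$ forces touchdown. Whether $T_m$ can be finite was left open there, and likewise for three-dimensional devices in \cite{LW18,Ni21}. For $\beta=0$, finite time singularities at large voltage were obtained in \cite{ELW14}, without a description of their shape.

The shape is well understood for the second-order small gap model $\beta=\e=0$. There the rescaled gap tends to a constant and the final profile contains a logarithmic correction \cite{FG93,MZ97}. Bending changes this picture. In the fourth-order small gap model, Lindsay and Lega \cite{LL12} found numerically that solutions approach an exactly self-similar solution, whose profile is a \emph{non-constant} solution to
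\begin{equation}\label{prof}
F''''+\frac y4F'-\frac13F+\frac1{F^2}=0\ ,\quad y\in\R\ .
\end{equation}
They computed this profile and its spectrum. Similar numerical findings for fourth-order blow-up problems go back to \cite{BGW04}. We know of no published proof that such a solution to \eqref{prof} exists or that it is stable. Neither the maximum principle nor the weighted energy of the second-order theory is available, and the linearization of \eqref{prof} is not self-adjoint.

We prove existence and stability, and we show that the same profile governs touchdown in the free boundary problem.

\begin{theorem}\label{T1}
Equation \eqref{prof} has an even positive solution $F\in C^\infty(\R)$ such that $1.17<F(0)<1.2$ and
\[
c_*:=\lim_{|y|\to\infty}|y|^{-4/3}F(y)\in(0.89,0.92)\ .
\]
\end{theorem}

From now on, $F$ is the solution constructed in Section~\ref{sec:prof}. For $\theta>0$, $\xi\in I$, and $\varphi\in H^2(I)$, set
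\begin{align*}
h_{\theta,\xi}(x)&:=(\lambda\theta)^{1/3}F\Big(\frac{x-\xi}{(\beta\theta)^{1/4}}\Big)\ ,\\
\|\varphi\|_{\theta,\xi}&:=\|\partial_x^2\varphi\|_{L_2(I)}+\theta^{-3/8}|\varphi(\xi)|+\theta^{-1/8}|\partial_x\varphi(\xi)|\ .
\end{align*}
The norm $\|h_{\theta,\xi}\|_{\theta,\xi}$ is of order $\theta^{-1/24}$ as $\theta\to0$. A perturbation which is bounded in this norm is therefore of lower order.

\begin{theorem}\label{T2}
Let $\beta,\lambda>0$, $\tau,a,\e\ge0$, and $M\ge2$. There are $\theta_0>0$ and $C>0$ with the following property. Let $0<\theta\le\theta_0$ and $|\xi^0|\le1-1/M$, and let $u^0\in H_D^4(I)$ satisfy
\begin{equation}\label{data}
\|1+u^0-h_{\theta,\xi^0}\|_{\theta,\xi^0}\le M\ ,\qquad 1+u^0\ge\frac{h_{\theta,\xi^0}}M\ \text{ in }I\ .
\end{equation}
Then $T:=T_m$ is finite, and there is $x_*\in I$ such that, for all $t\in[0,T)$,
\begin{equation}\label{concl}
\|1+u(t)-h_{T-t,x_*}\|_{T-t,x_*}\le C\ ,\qquad 1+u(t)\ge\frac{h_{T-t,x_*}}C\ \text{ in }I\ .
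\end{equation}
Moreover, $|T-\theta|\le C\theta^{25/24}$ and $|x_*-\xi^0|\le C\theta^{7/24}$.
\end{theorem}

To produce such data, fix any $\xi^0\in I$ and a cut-off function $\zeta\in C_0^\infty(I)$ with $0\le\zeta\le1$ and $\zeta=1$ near $\xi^0$. For $M$ large and all small $\theta$, the function $u^0=\zeta(h_{\theta,\xi^0}-1)$ satisfies \eqref{data}, and so does every element of $H^4_D(I)$ which is close enough to it in $H^2(I)$. Theorem~\ref{T2} thus applies to a non-empty open set of data. No symmetry is assumed, and neither $\lambda$ nor $\e$ is restricted.

\begin{corollary}\label{C1}
The solutions in Theorem~\ref{T2} have the following properties as $t\to T$.
\begin{itemize}
\item[(i)] Locally uniformly in $y\in\R$,
\[
\frac{1+u\big(t,x_*+(\beta(T-t))^{1/4}y\big)}{(\lambda(T-t))^{1/3}}=F(y)+O\big((T-t)^{1/24}\big)\ .
\]
\item[(ii)] $u(t)$ converges uniformly to a function $u_*$ which equals $-1$ only at $x_*$, and
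\[
1+u_*(x)=c_*\Big(\frac\lambda\beta\Big)^{1/3}|x-x_*|^{4/3}+O\big(|x-x_*|^{3/2}\big)\ .
\]
\item[(iii)] Both energies diverge at the same rate:
\[
(T-t)^{1/12}\big(\mathcal E_m(u(t)),\lambda\mathcal E_e(u(t))\big)\longrightarrow\beta^{1/4}\lambda^{2/3}\Big(\frac12\int_\R|F''|^2\,\rd y\ ,\ \int_\R\frac{\rd y}F\Big)\ .
\]
\end{itemize}
\end{corollary}

The leading terms do not depend on $u^0$, $\tau$, $a$, or $\e$. In this sense the small gap approximation becomes exact at touchdown, however large the aspect ratio is. These are stability results. We do not prove that every touchdown has this form, nor that the solution starting from $u^0=0$ does.

The proof of Theorem~\ref{T2} rests on the following observation. If $\partial_t\varphi+\partial_x^4\varphi=V\varphi$, then $\int(|\partial_x^2\varphi|^2-U\varphi^2)\,\rd x$ is non-increasing as soon as the weight satisfies the Riccati inequality $\partial_tU\ge(V-U)^2/2$. For the linearization at the self-similar solution we exhibit such a weight below the Hardy--Rellich potential $9/(16x^4)$. The functional then has exactly two negative directions, and these are removed by adjusting the time and the place of touchdown. This adjustment is the classical modulation method, see e.g. \cite{We85}. Since the functional is at the level of the bending energy, it is compatible with the clamped boundary conditions, and only an $L_2$-estimate of the non-local force is needed.

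For Theorem~\ref{T1} we correct an explicit approximate profile. This strategy has been used for other equations, for instance in \cite{BD18,CHH21} and, with Chebyshev expansions, in \cite{DS24}. Here the linearized operator is controlled by a single multiplier. The approximate profile is given by a polynomial of degree $13$, and its residual is bounded by a finite computation with rational numbers, recorded in Table~\ref{tab}.

\medskip

Section~\ref{sec:prop} contains the estimate of the electrostatic force and the construction of the Lyapunov functional. Theorem~\ref{T2} and Corollary~\ref{C1} are proved in Section~\ref{sec:stab}. The construction of $F$ is independent of these sections and is deferred to Section~\ref{sec:prof}.

\section{Some properties of the electrostatic force and of the profile}\label{sec:prop}

We write $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product in $L_2(I)$ or $L_2(\R)$, and $\langle y\rangle:=1+|y|$. Given $p=(b,\xi)\in(0,1]\times I$, we put
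\[
d(x)=d_p(x):=b^{1/4}+|x-\xi|\ ,\quad x\in I\ .
\]
For $\gamma>1/2$ we have $\|d^{-\gamma}\|_2\le C_\gamma b^{1/8-\gamma/4}$. In particular,
\begin{equation}\label{dint}
\|d^{-2/3}\|_2\le Cb^{-1/24}\ ,\quad\|d^{-7/3}\|_2\le Cb^{-11/24}\ ,\quad\|d^{-8/3}\|_2\le Cb^{-13/24}\ .
\end{equation}

\subsection{Electrostatic force}\label{sec:force}

We use two known facts, both obvious for $\e=0$. Let $\kappa\in(0,1)$.
\begin{itemize}
\item[(G1)] On the set of $v\in H_D^3(I)$ with $\|v\|_{H^3(I)}<1/\kappa$ and $v>-1+\kappa$, we have $\psi_v\in H^2(\Omega(v))$, and $g$ is Lipschitz continuous with values in $L_2(I)$ \cite[Proposition~2.1]{LW14}.
\item[(G2)] On the set of $v\in H_D^2(I)$ with $\|v\|_{H^2(I)}\le1/\kappa$ and $v\ge-1+\kappa$, the map $g$ is bounded in $L_2(I)$.
\end{itemize}
To see (G2), let $\phi_v(x,\eta):=\psi_v(x,(1+v(x))\eta-1)$. By \cite[Proposition~4.1]{LW16}, $\partial_\eta\phi_v$ is bounded in $H^1(I\times(0,1))$ on this set. Its trace is thus bounded in $L_4(I)$, and $g(v)=(1+\e^2|\partial_xv|^2)(1+v)^{-2}|\partial_\eta\phi_v(\cdot,1)|^2$.

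\begin{proof}[Proof of Proposition~\ref{wp}]
The operator $-\beta\partial_x^4$ with domain $H_D^4(I)$ generates an analytic semigroup on $L_2(I)$. By (G1), the usual fixed point argument in $H_D^3(I)$ gives a unique maximal solution with the stated regularity, as in \cite{LW14}. If it stays bounded in $H^2(I)$ and away from $-1$, then $\partial_tu+\beta\partial_x^4u$ is bounded in $L_2(I)$ by (G2). Duhamel's formula bounds $u$ in $H^3(I)$, and the solution is global.
\end{proof}

Near touchdown, $\|(1+u)^{-2}\|_2$ will be of order $b^{-13/24}$. The next lemma shows that the non-local part of the force is smaller. It is essential later that $11/24<1/2$.

\begin{lemma}\label{force}
For $K\ge2$ there are $b_1(K)>0$ and $C(K)>0$ with the following property. Let $b\le b_1(K)$, $|\xi|\le1-1/K$, and $u\in H_D^4(I)$. Assume that $h:=1+u$ satisfies
\[
\frac{d^{4/3}}K\le h\le Kd^{4/3}\ ,\qquad|\partial_xh|\le Kd^{1/3}\ ,\qquad\|\partial_x^2h\|_{L_2(\{d\ge r\})}\le Kr^{-1/6}
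\]
for all $r\in(0,1]$. Then $\|g(u)-h^{-2}\|_2\le C(K)b^{-11/24}$.
\end{lemma}

\begin{proof}
We may assume $\e>0$. Constants in this proof depend on $K$ and $\e$. Let $\delta\in(0,1/(2K))$ be small and $b_1:=\delta^4$. The maximum principle gives $0\le\psi_u\le1$.

\noindent\textbf{Step 1: Points close to $\xi$.} Fix $x_0$ with $|x_0-\xi|\le\delta$, and put $d_0:=d(x_0)$, $h_0:=h(x_0)$, and $c:=1/(4K^2)$. The interval $|x-x_0|\le cd_0$ lies in $I$, and on it $d_0/2\le d\le2d_0$ and $cd_0|\partial_xh|\le h_0/2$. Set
\[
H(X):=\frac{h(x_0+\e h_0X)}{h_0}\ ,\quad\Psi(X,Z):=\psi_u(x_0+\e h_0X,h_0Z-1)\ ,\quad N:=\frac{cd_0}{\e h_0}\ .
\]
Then $1/N\le Cd_0^{1/3}$, so that $N\ge2$ if $\delta$ is small. Also $H(0)=1$ and
\[
\|H'\|_{L_\infty(-N,N)}\le\frac1{2N}\ ,\qquad\|H''\|_{L_2(-N,N)}\le Ch_0^{1/2}d_0^{-1/6}\le Cd_0^{1/2}\ .
\]
Hence $1/2\le H\le3/2$ on $[-N,N]$ and $\|H-1\|_{C^{1,1/2}([-2,2])}\le Cd_0^{1/3}$.

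The function $\Theta:=\Psi-Z$ is harmonic in $\{|X|<N,\ 0<Z<H(X)\}$. It vanishes at the bottom, equals $1-H$ at the top, and is bounded by $3/2$ in absolute value. Thus $|\Theta|\le2|X|/N$ on the whole boundary, and comparison with a harmonic function gives
\[
|\Theta(X,Z)|\le\frac{2\cosh X\,\cos Z}{N\cos(3/2)}\ .
\]
Now $\Theta-1+H$ vanishes at the top and has Laplacian $\partial_X(H')$. The local $C^{1,1/2}$-estimate at the boundary \cite[Corollary~8.36]{GT01} bounds its gradient at $(0,1)$ by its supremum over $|X|\le2$ and the $C^{1/2}$-norm of $H'$ on $[-2,2]$. Therefore $|\nabla\Theta(0,1)|\le Cd_0^{1/3}$. Since $g(u)(x_0)=h_0^{-2}|\nabla\Psi(0,1)|^2$, we obtain
\begin{equation}\label{gin}
|g(u)-h^{-2}|\le Cd^{-7/3}\quad\text{for }|x-\xi|\le\delta\ .
\end{equation}

\noindent\textbf{Step 2: The remaining points.} Take $\zeta\in C_0^\infty(\xi-\delta,\xi+\delta)$ with $0\le\zeta\le1$, with $\zeta=1$ for $|x-\xi|\le\delta/2$, and with $C^2$-norm depending only on $\delta$. The function $\tilde u:=(1-\zeta)u+\zeta\max u$ satisfies $\tilde u\ge u$, $1+\tilde u\ge1/C$, and $\|\tilde u\|_{H^2(I)}\le C$. By (G2), $\|g(\tilde u)\|_2\le C$.

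The maximum principle yields $\psi_{\tilde u}\le\psi_u\le1$ in $\Omega(u)$. For $|x-\xi|>\delta$ the two graphs coincide and both potentials equal $1$ on them. Hence $0\le\partial_z\psi_u\le\partial_z\psi_{\tilde u}$ there, and so $g(u)\le g(\tilde u)$. Since also $h^{-2}\le C$ for $|x-\xi|>\delta$, the lemma follows from \eqref{gin} and \eqref{dint}.
\end{proof}

\subsection{The profile and a quadratic form}

Define
\begin{equation}\label{defs}
\Lambda v:=\frac v3-\frac y4v'\ ,\qquad\sigma(y):=\frac1{1+0.34\,y^2}\ ,\qquad V_*:=0.0365\,\sigma^2(9+25\sigma)\ .
\end{equation}
Equation \eqref{prof} reads $F''''-\Lambda F+F^{-2}=0$. The following properties are proved in Section~\ref{sec:prof}.

\begin{proposition}\label{Fprop}
The profile satisfies $|F^{(k)}|\le C_k\langle y\rangle^{4/3-k}$ for all $k\ge0$, and
\[
V:=2F^{-3}\le V_*\ \text{ in }\R\ .
\]
\end{proposition}

The weight announced in the introduction is
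\[
U:=0.065\,\sigma^2+0.13\,\sigma^3+0.16\,\sigma^4+0.05\,\sigma^5\ .
\]

\begin{lemma}\label{ric}
We have $\sup_\R y^4U<9/16$, $|V-U|\le\sigma^2$, and
\begin{equation}\label{ricc}
\Gamma:=2U+\frac y2U'-(V-U)^2\ge\frac{\sigma^4}{2000}\ .
\end{equation}
\end{lemma}

\begin{proof}
Since $y\sigma'=-2\sigma(1-\sigma)$,
\[
2U+\frac y2U'=\sigma^4\big(0.07+0.49\,\sigma+0.25\,\sigma^2\big)\ .
\]
This is positive, so $y^4U$ increases on $(0,\infty)$. Its limit is $0.065/0.1156<9/16$.

As $0<\sigma\le1$, we have $2U\le\sigma^2(0.13+0.68\,\sigma)\le V_*$. Together with $0\le V\le V_*$ this gives
\[
|V-U|\le V_*-U=\sigma^2\big(0.2635+0.7825\,\sigma-0.16\,\sigma^2-0.05\,\sigma^3\big)\le\sigma^2\ .
\]
Expanding the square, we find
\begin{align*}
\sigma^{-4}\Gamma\ge{}&0.00056775+\sigma\big(0.0776225-0.27798625\,\sigma+0.27675\,\sigma^2\big)\\
&+\sigma^4\big(0.05265-0.016\,\sigma-0.0025\,\sigma^2\big)\ .
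\end{align*}
The first bracket has negative discriminant, and the second is positive on $[0,1]$.
\end{proof}

Let $\cH:=\{v\in H^2_{loc}(\R):v''\in L_2(\R)\}$ with norm $\|v\|_\cH:=\|v''\|_2+|v(0)|+|v'(0)|$. On the subspace $\cH_0$ where $v(0)=v'(0)=0$ we have the classical Hardy--Rellich inequality
\begin{equation}\label{HR}
\int_\R|v''|^2\,\rd y\ge\frac9{16}\int_\R\frac{v^2}{y^4}\,\rd y\ .
\end{equation}
Consequently, the form
\[
\cB(v_1,v_2):=\int_\R\big(v_1''v_2''-Uv_1v_2\big)\,\rd y
\]
is bounded on $\cH$ and, by Lemma~\ref{ric}, coercive on $\cH_0$.

Translations in time and in space correspond to the functions
\[
e_0:=\Lambda F=F''''+F^{-2}\ ,\qquad e_1:=F'\ .
\]
By Proposition~\ref{Fprop},
\begin{equation}\label{edec}
|e_j^{(k)}|\le C_k\langle y\rangle^{1/3-k}\ ,\quad k\ge0\ ,\ j=0,1\ .
\end{equation}

\begin{proposition}\label{coer}
The matrix $(\cB(e_i,e_j))$ is diagonal and negative definite. There are $c,C>0$ such that
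\begin{equation}\label{co}
\cB(v,v)\ge c\|v\|_\cH^2-C\big(\cB(v,e_0)^2+\cB(v,e_1)^2\big)\ ,\quad v\in\cH\ .
\end{equation}
\end{proposition}

\begin{proof}
The matrix is diagonal because $e_0$ is even and $e_1$ is odd. The function $W=b^{1/3}F(b^{-1/4}x)$ solves $\partial_bW=\partial_x^4W+W^{-2}$. Differentiating in $b$ and in $x$ at $b=1$ gives
\begin{equation}\label{eig}
e_j''''-Ve_j=\Lambda e_j-\mu_je_j\ ,\qquad\mu_0=1\ ,\quad\mu_1=\frac14\ .
\end{equation}
Let $e=e_j$. We have $(\Lambda e)''=-e''/6-ye'''/4$, and \eqref{edec} allows us to integrate by parts. Thus
\[
\langle e''''-Ue,\Lambda e\rangle=-\frac1{24}\cB(e,e)-\frac14\int_\R\Big(2U+\frac y2U'\Big)e^2\,\rd y\ .
\]
We also have the algebraic identity
\begin{equation}\label{sq}
(e''''-Ue)(e''''-Ve)=\Big(e''''-\frac{U+V}2e\Big)^2-\frac{(V-U)^2}4e^2\ .
\end{equation}
Multiplying \eqref{eig} by $e''''-Ue$ and integrating, we obtain
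\[
-\Big(\mu_j+\frac1{24}\Big)\cB(e,e)=\Big\|e''''-\frac{U+V}2e\Big\|_2^2+\frac14\int_\R\Gamma e^2\,\rd y>0\ .
\]

So $\cB$ is negative definite on $\mathcal N:=\operatorname{span}\{e_0,e_1\}$. In particular $\mathcal N\cap\cH_0=\{0\}$, and $\cH=\cH_0\oplus\mathcal N$ since $\cH_0$ has codimension two. Suppose that $v$ is $\cB$-orthogonal to $\mathcal N$, and write $v=v_0+e$ with $v_0\in\cH_0$ and $e\in\mathcal N$. Then
\[
\cB(v,v)=\cB(v_0,v_0)-\cB(e,e)\ge c\big(\|v_0\|_\cH^2+\|e\|_\cH^2\big)\ge\frac c2\|v\|_\cH^2\ .
\]
For general $v$, \eqref{co} follows after subtracting the $\cB$-orthogonal projection onto $\mathcal N$.
\end{proof}

\section{Stability of self-similar touchdown}\label{sec:stab}

Fix $M\ge2$. In this section, $C$ and $c$ denote positive constants depending only on $M$ and the parameters in \eqref{ueq}--\eqref{psi}. Dependence on a further constant $K$ is always displayed.

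Set $\omega:=(\beta/\lambda)^{1/3}$ and $w(t,x):=\omega(1+u(t/\beta,x))$. Then, for $0\le t<\beta T_m$,
\begin{equation}\label{weq}
\partial_tw+\partial_x^4w+w^{-2}=f:=\frac{\tau+a\|\partial_xu\|_2^2}\beta\,\partial_x^2w-\frac{g(u)-(1+u)^{-2}}{\omega^2}\ .
\end{equation}
We consider parameters $p=(b,\xi)$ with $0<b\le1$ and $|\xi|\le1-1/(2M)$. We write $\|\cdot\|_p:=\|\cdot\|_{b,\xi}$ and
\[
y:=\frac{x-\xi}{b^{1/4}}\ ,\qquad W_p:=b^{1/3}F(y)\ ,\qquad V_p:=\frac{V(y)}b=\frac2{W_p^3}\ ,\qquad U_p:=\frac{U(y)}b\ .
\]
To meet the boundary conditions, fix $\chi\in C_0^\infty(I)$ with $0\le\chi\le1$ and $\chi=1$ for $|x|\le1-1/(4M)$, and put
\[
\widehat W_p:=\chi W_p+(1-\chi)\omega\ .
\]
Proposition~\ref{Fprop} gives
\begin{equation}\label{West}
W_p\ge cd^{4/3}\ ,\qquad|\partial_x^kW_p|\le C_kd^{4/3-k}\ ,\qquad\|\widehat W_p-W_p\|_p\le C\ .
\end{equation}
Taylor's formula and \eqref{HR} give, for $\varphi\in H^2(I)$,
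\begin{equation}\label{pest}
\|d^{-3/2}\varphi\|_{L_\infty(I)}+\|d^{-1/2}\partial_x\varphi\|_{L_\infty(I)}+\|d^{-2}\varphi\|_2\le C\|\varphi\|_p\ .
\end{equation}
If $\bar p=(\bar b,\bar\xi)$ satisfies $|\ln(\bar b/b)|+b^{-1/4}|\bar\xi-\xi|\le\eta\le1$, then $d_p$ and $d_{\bar p}$ are comparable. By \eqref{pest}, so are $\|\cdot\|_p$ and $\|\cdot\|_{\bar p}$. Since $b\partial_bW_p=b^{1/3}e_0(y)$ and $-b^{1/4}\partial_\xi W_p=b^{1/3}e_1(y)$, we also deduce from \eqref{edec} that
\begin{equation}\label{shift}
\|W_{\bar p}-W_p\|_p+\|\widehat W_{\bar p}-\widehat W_p\|_p\le C\eta\,b^{-1/24}\ .
\end{equation}

Given $w\in\omega+H_D^4(I)$ and $p$, define $\varphi\in H_D^4(I)$ and $v\in\cH$ by
\[
\varphi(x):=w(x)-\widehat W_p(x)=b^{1/3}v(y)\ ,
\]
both being extended by zero. Then $\|v\|_\cH=b^{1/24}\|\varphi\|_p$. We call $(w,p)$ \emph{$K$-admissible} if
\[
\|\varphi\|_p\le K\qquad\text{and}\qquad w\ge d^{4/3}/K\ \text{ in }I\ .
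\]
In that case \eqref{dint}, \eqref{West}, and \eqref{pest} imply
\begin{equation}\label{adm}
w\le C(K)d^{4/3}\ ,\qquad|\partial_xw|\le C(K)d^{1/3}\ ,\qquad\|\partial_x^2w\|_2\le C(K)b^{-1/24}\ ,
\end{equation}
as well as $\|\partial_x^2w\|_{L_2(\{d\ge r\})}\le C(K)r^{-1/6}$ for $r\in(0,1]$.

\begin{lemma}\label{res}
Let $w$ solve \eqref{weq}. If $(w(t),p)$ is $K$-admissible and $b$ is small enough in terms of $K$, then, at time $t$,
\begin{equation}\label{rho}
\partial_tw=-\partial_x^4\varphi+V_p\varphi-\partial_b\widehat W_p+\varrho\ ,\qquad\|f\|_2+\|\varrho\|_2\le C(K)b^{-11/24}\ .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $f$ follows from \eqref{adm} and Lemma~\ref{force}. By \eqref{weq},
\[
\varrho-f=\partial_b\widehat W_p-\partial_x^4\widehat W_p-w^{-2}-V_p\varphi\ .
\]
For $|x|\ge1-1/(4M)$ we have $d\ge1/(4M)$. Since $\partial_bW_p=\partial_x^4W_p+W_p^{-2}$, each term is bounded by $C(K)$ there. For the other values of $x$,
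\[
|\varrho-f|=\big|W_p^{-2}-(W_p+\varphi)^{-2}-2W_p^{-3}\varphi\big|\le C(K)d^{-16/3}\varphi^2\le C(K)d^{-7/3}\ .
\]
We conclude with \eqref{dint}.
\end{proof}

The parameters will be determined by two orthogonality conditions. Let $\chi_p(y):=\chi(\xi+b^{1/4}y)$ and $m_j:=(\partial_y^4-U)(\chi_pe_j)$, and define
\[
J_j(w,p):=\cB(v,\chi_pe_j)=\int_\R v\,m_j\,\rd y\ ,\quad j=0,1\ .
\]
Written as an integral in $x$, this is a smooth function of $w\in L_2(I)$ and $p$. We use the derivatives $D_0:=b\partial_b$ and $D_1:=-b^{1/4}\partial_\xi$, taken at fixed $w$.

\begin{lemma}\label{jac}
With $o(1)$ tending to zero as $b\to0$, uniformly in $\xi$ and $w$,
\begin{equation}\label{DJ}
D_iJ_j=-\cB(\chi_pe_i,\chi_pe_j)+O(\|v\|_\cH)=-\cB(e_i,e_j)+o(1)+O(\|v\|_\cH)\ .
\end{equation}
If $b$ is small and $J_0=J_1=0$, then
\begin{equation}\label{Pco}
c\|\varphi\|_p^2\le\mathcal P:=\int_I\big(|\partial_x^2\varphi|^2-U_p\varphi^2\big)\,\rd x\le C\|\varphi\|_p^2\ .
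\end{equation}
\end{lemma}

\begin{proof}
We have $|\chi_p^{(k)}|\le C_k\langle y\rangle^{-k}$, and $\chi_p=1$ for $|y|\le b^{-1/4}/(4M)$. At fixed $y$, $D_0\chi_p=y\chi_p'/4$ and $D_1\chi_p=-\chi_p'$. Hence \eqref{edec} shows that $\|(1-\chi_p)e_j\|_\cH=o(1)$ and
\begin{equation}\label{mdec}
|m_j^{(k)}|\le C_k\langle y\rangle^{-11/3-k}\ ,\qquad|D_im_j|\le C\langle y\rangle^{-11/3}\ .
\end{equation}
Still at fixed $y$,
\[
D_0v=-\chi_pe_0-\Lambda v\ ,\qquad D_1v=-\chi_pe_1-v'\ .
\]
Since $|v|+\langle y\rangle|v'|\le C\langle y\rangle^{3/2}\|v\|_\cH$ and $3/2-11/3<-1$, we obtain \eqref{DJ}.

If $J_j=0$, then $\cB(v,e_j)=\cB(v,(1-\chi_p)e_j)=o(1)\|v\|_\cH$. As $\mathcal P=b^{-1/12}\cB(v,v)$, the bounds \eqref{Pco} follow from Proposition~\ref{coer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\textbf{Step 1: Choice of the parameters.} Let $b^0:=\beta\theta$. For small $q\in\R^2$, set
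\[
p_q:=\big(b^0\exp(q_0),\ \xi^0-(b^0)^{1/4}q_1\big)\ .
\]
By \eqref{data}, \eqref{West}, and \eqref{shift}, the function $v$ associated with $(w(0),p_q)$ satisfies $\|v\|_\cH\le C(|q|+\theta^{1/24})$. So $q\mapsto(J_0,J_1)(w(0),p_q)$ is $O(\theta^{1/24})$ at $q=0$. By \eqref{DJ}, its Jacobian is within $O(|q|)+o(1)$ of a fixed invertible matrix. For small $\theta$, the contraction principle provides a zero with $|q|\le C\theta^{1/24}$.

Call the corresponding parameter $p(0)$. Then
\begin{equation}\label{init}
|b(0)-\beta\theta|\le C\theta^{25/24}\ ,\qquad|\xi(0)-\xi^0|\le C\theta^{7/24}\ .
\end{equation}
By \eqref{data} and \eqref{shift}, $(w(0),p(0))$ is $K_0$-admissible for some $K_0\le C$.

Let $K>K_0$ be a constant to be chosen. In what follows, $\theta$ is small in terms of $K$. The implicit function theorem continues $p(0)$ to a $C^1$-curve $p(t)$ with
\begin{equation}\label{orth}
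J_0(w(t),p(t))=J_1(w(t),p(t))=0\ .
\end{equation}
Let $[0,T_*)\subset[0,\beta T_m)$ be the largest interval on which this curve exists, $0<b(t)\le2b(0)$, $|\xi(t)|\le1-1/(2M)$, and $(w(t),p(t))$ is $K$-admissible. Then $T_*>0$, and $\|v\|_\cH\le Kb^{1/24}$ on $[0,T_*)$.

\smallskip
\noindent\textbf{Step 2: Evolution of the parameters.} As a function of $x$, $m_j$ has compact support in $I$. By \eqref{rho}, \eqref{mdec}, and \eqref{DJ},
\[
b\,\partial_wJ_j[\partial_tw]=\int_\R\big(-v''m_j''+(Vv-\chi_pe_0+b^{2/3}\varrho)m_j\big)\,\rd y
\]
differs from $D_0J_j$ by at most $C(K)b^{1/24}$. Here we used that the norm of $b^{2/3}\varrho$ in $L_2(\rd y)$ is at most $C(K)b^{1/12}$. Differentiating \eqref{orth} in time therefore gives
\[
\big|(1+\dot b)D_0J_j-b^{3/4}\dot\xi\,D_1J_j\big|\le C(K)b^{1/24}\ ,\quad j=0,1\ .
\]
The matrix $(D_iJ_j)$ has a bounded inverse, so
\begin{equation}\label{mod}
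|1+\dot b|+b^{3/4}|\dot\xi|\le C(K)b^{1/24}\ .
\end{equation}
In particular $-3/2\le\dot b\le-1/2$. It follows that $T_*\le2b(0)$ and
\begin{equation}\label{tint}
\int_0^{T_*}b^{-\gamma}\,\rd t\le C_\gamma\theta^{1-\gamma}\quad(0<\gamma<1)\ ,\qquad|\xi(t)-\xi(0)|\le C(K)\theta^{7/24}\ .
\end{equation}

\smallskip
\noindent\textbf{Step 3: The Lyapunov estimate.} By \eqref{rho},
\[
\partial_t\varphi=-\partial_x^4\varphi+V_p\varphi+\varrho-(1+\dot b)\partial_b\widehat W_p-\dot\xi\,\partial_\xi\widehat W_p\ .
\]
The conditions \eqref{orth} say exactly that $S:=\partial_x^4\varphi-U_p\varphi$ is orthogonal in $L_2(I)$ to $\partial_b\widehat W_p$ and $\partial_\xi\widehat W_p$. The function $\varphi$ is continuous in $H_D^4(I)$ and continuously differentiable in $L_2(I)$. Hence
\[
\frac12\dot{\mathcal P}=-\langle S,\partial_x^4\varphi-V_p\varphi\rangle+\langle S,\varrho\rangle-\frac12\int_I(\partial_tU_p)\varphi^2\,\rd x\ .
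\]
We have $\partial_tU_p=-\dot b\,b^{-2}(U+yU'/4)-\dot\xi\,b^{-5/4}U'$, so \eqref{mod} implies
\[
\Big|\partial_tU_p-b^{-2}\Big(U+\frac y4U'\Big)\Big|\le C(K)b^{-23/24}d^{-4}\ .
\]
Put $Y:=\partial_x^4\varphi-(U_p+V_p)\varphi/2$. Using the identity \eqref{sq} and \eqref{pest}, we find
\[
\frac12\dot{\mathcal P}\le-\|Y\|_2^2-\frac1{4b^2}\int_I\Gamma(y)\varphi^2\,\rd x+\|S\|_2\|\varrho\|_2+C(K)b^{-23/24}\ .
\]
Since $S=Y+(V_p-U_p)\varphi/2$, Lemma~\ref{ric} shows that the first two terms on the right add up to at most $-c\|S\|_2^2$. Young's inequality and \eqref{rho} then give
\[
\dot{\mathcal P}\le C\|\varrho\|_2^2+C(K)b^{-23/24}\le C(K)b^{-23/24}\ .
\]
By \eqref{tint} and \eqref{Pco},
\begin{equation}\label{imp1}
\|\varphi(t)\|_{p(t)}^2\le CK_0^2+C(K)\theta^{1/24}\le K_1^2\ ,\quad t\in[0,T_*)\ ,
\end{equation}
where $K_1$ does not depend on $K$.

\smallskip
\noindent\textbf{Step 4: The lower bound.} By \eqref{West}, \eqref{pest}, and \eqref{imp1}, there are $\delta,c_1>0$, independent of $K$, such that
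\[
w=W_p+\varphi\ge d^{4/3}\big(c-CK_1d^{1/6}\big)\ge c_1d^{4/3}\quad\text{where }d\le\delta\ .
\]
On the rest of $I$ we compare $w(t)$ with $w(0)$. From \eqref{weq}, \eqref{dint}, \eqref{adm}, and \eqref{rho},
\begin{equation}\label{wt}
\|\partial_tw\|_{H^{-2}(I)}\le C(K)b^{-13/24}\ ,\qquad\|w\|_{W_\infty^1(I)}\le C(K)\ .
\end{equation}
Thus $\|w(t)-w(0)\|_{H^{-2}(I)}\le C(K)\theta^{11/24}$. The embedding of $W_\infty^1(I)$ in $C([-1,1])$ is compact. By Ehrling's lemma, $\|w(t)-w(0)\|_{L_\infty(I)}$ therefore tends to zero as $\theta\to0$, uniformly in $t$ and in the data. The same is true of $\|d_{p(t)}-d_{p(0)}\|_{L_\infty(I)}$. As $w(0)\ge d_{p(0)}^{4/3}/K_0$, we get $w\ge d^{4/3}/(2K_0)$ where $d\ge\delta$.

\smallskip
\noindent\textbf{Step 5: Conclusion.} Choose $K:=2\max\{K_1,2K_0,1/c_1\}$, and then $\theta_0$ small. On $[0,T_*)$ the pair $(w,p)$ is $(K/2)$-admissible, $b\le b(0)$, and $|\xi|\le1-3/(4M)$. By \eqref{mod} and \eqref{tint}, $p(t)$ has a limit $(b_*,x_*)$ as $t\to T_*$.

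Suppose that $b_*>0$. Then $w$ is bounded in $H^2(I)$ and bounded away from zero on $[0,T_*)$, so $T_*<\beta T_m$ by Proposition~\ref{wp}. The implicit function theorem extends $p$ beyond $T_*$ within the prescribed bounds, which is a contradiction. Hence $b_*=0$. Then $w(t,\xi(t))\le Cb^{1/3}\to0$, and so $\beta T_m=T_*<\infty$.

Integrating \eqref{mod} from $t$ to $T_*$ gives
\[
|b(t)-(T_*-t)|\le C(T_*-t)^{25/24}\ ,\qquad|\xi(t)-x_*|\le C(T_*-t)^{7/24}\ .
\]
At $t=0$, together with \eqref{init}, these are the asserted bounds on $T$ and $x_*$. They also allow us to apply \eqref{shift} with $\bar p=(T_*-t,x_*)$ and $\eta=Cb^{1/24}$. With \eqref{West} and \eqref{imp1} we obtain $\|w(t)-W_{\bar p}\|_{\bar p}\le C$ and $w(t)\ge W_{\bar p}/C$. In the original variables this is \eqref{concl}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Write $\theta=T-t$, $h=h_{\theta,x_*}$, and $d=\theta^{1/4}+|x-x_*|$. By \eqref{concl} and \eqref{pest},
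\begin{equation}\label{ptw}
|1+u-h|\le Cd^{3/2}\ ,\qquad1+u\ge cd^{4/3}\ ,\qquad|\partial_xu|\le Cd^{1/3}\ .
\end{equation}
The first bound gives (i). By \eqref{wt}, $u(t)$ converges in $H^{-2}(I)$ and is relatively compact in $C([-1,1])$, so it converges uniformly. Since $h\to c_*(\lambda/\beta)^{1/3}|x-x_*|^{4/3}$, passing to the limit in \eqref{ptw} gives (ii).

The limit of $\mathcal E_m$ follows from \eqref{concl} by scaling. For $\mathcal E_e$ we use the bounds
\[
\int_I\frac{\rd x}{1+u}\le\mathcal E_e(u)\le\int_I\frac{1+\e^2|\partial_xu|^2}{1+u}\,\rd x\ .
\]
As in \cite{LW16}, they come from the Cauchy--Schwarz inequality in $z$ and from Dirichlet's principle with the test function $(1+z)/(1+u)$. Neither argument depends on the sign of $u$. By \eqref{ptw},
\[
\Big|\mathcal E_e(u)-\int_I\frac{\rd x}h\Big|\le C\int_Id^{-7/6}\,\rd x\le C\theta^{-1/24}\ ,
\]
and a change of variables completes the proof of (iii).
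\end{proof}

\section{Existence of a solution to \eqref{prof}}\label{sec:prof}

It remains to prove Theorem~\ref{T1} and Proposition~\ref{Fprop}. We keep the notation \eqref{defs} and put $\mathcal A:=\partial_y^4-\Lambda$, so that \eqref{prof} reads $\mathcal AF+F^{-2}=0$. We look for $F=G+v$ with $G$ explicit and $v$ in
\[
\cX:=\{v\in H^4_{loc}(\R):v\text{ is even},\ v''\in H^2(\R),\ \Lambda v\in L_2(\R)\}\ ,
\]
equipped with the norm $\|v''\|_{H^2(\R)}+\|\Lambda v\|_2$. For $v\in\cX$ we have $v'(0)=0$, and hence
\begin{equation}\label{tay}
\Lambda v(y)=\frac{v(0)}3+\int_0^y\Big(\frac y{12}-\frac\eta3\Big)v''(\eta)\,\rd\eta\ .
\end{equation}
So the norm controls $v(0)$, and $\cX$ is a Banach space which embeds continuously in $\cH$.

\subsection{Auxiliary results}

\begin{lemma}\label{iso}
For $v\in\cX$,
\begin{equation}\label{id}
\langle v'''',\Lambda v\rangle=-\frac1{24}\|v''\|_2^2\ .
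\end{equation}
The operator $\mathcal A$ is an isomorphism from $\cX$ onto the even functions in $L_2(\R)$. If $\mathcal Av\in H^k(\R)$, then $v''\in H^{k+1}(\R)$.
\end{lemma}

\begin{proof}
Let $\zeta_n:=\zeta(\cdot/n)$, where $\zeta\in C_0^\infty(\R)$ equals $1$ near $0$. Integrating by parts and using $(\Lambda v)''=-v''/6-yv'''/4$, we find
\[
\int_\R\zeta_nv''''\Lambda v\,\rd y=\int_\R\Big(\frac{(y\zeta_n)'}8-\frac{\zeta_n}6\Big)|v''|^2\,\rd y-\int_\R\big(2\zeta_n'v'''+\zeta_n''v''\big)\Lambda v\,\rd y\ .
\]
Letting $n\to\infty$ gives \eqref{id}. Consequently $\|\Lambda v\|_2^2+\|v''\|_2^2/24=-\langle\mathcal Av,\Lambda v\rangle$. With $v''''=\mathcal Av+\Lambda v$, this implies $\|v\|_\cX\le C\|\mathcal Av\|_2$.

Let $f$ be an even Schwartz function, and set
\[
\Phi(t,y):=\big(e^{-(1-t)\partial^4}f''\big)(t^{1/4}y)\ ,\qquad\phi(y):=\int_0^1t^{-5/6}\Phi(t,y)\,\rd t\ .
\]
Then $t\partial_t\Phi=\partial_y^4\Phi+y\partial_y\Phi/4$, so that
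\[
\phi''''+\frac y4\phi'+\frac\phi6=\int_0^1\partial_t\big(t^{1/6}\Phi\big)\,\rd t=f''\ .
\]
Plancherel's theorem gives $\|\Phi(t)\|_{H^{k+1}(\R)}\le C_kt^{-1/8}(1-t)^{-3/4}\|f\|_{H^k(\R)}$. As $5/6+1/8<1$, we infer that $\|\phi\|_{H^{k+1}(\R)}\le C_k\|f\|_{H^k(\R)}$.

Take an even $v$ with $v''=\phi$. Then $\mathcal Av-f$ is even and affine, hence constant. Since $\mathcal A1=-1/3$, adding a constant to $v$ gives $\mathcal Av=f$. Moreover $\Lambda v=v''''-f\in L_2(\R)$, so $v\in\cX$. The remaining assertions follow by density.
\end{proof}

The next estimate is uniform over all potentials between $0$ and $V_*$. It therefore applies directly to the nonlinear problem.

\begin{lemma}\label{apr}
Let $Z$ and $\rho$ be even functions with $0\le Z\le V_*$ and $\rho\in L_2(\R)$. Let $v\in\cX$ solve $\mathcal Av=Zv-\rho$, and put $R_0:=15\|\rho\|_{L_2(0,\infty)}$. Then $\|v\|_\cX\le CR_0$, the limit of $y^{-4/3}v(y)$ as $y\to\infty$ exists, and
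\begin{equation}\label{vpt}
|v(y)|\le\begin{cases}(3.45+\sqrt2\,y^{3/2})R_0\ ,&0\le y\le2\ ,\\ 3.55\,y^{4/3}R_0\ ,&y\ge2\ .\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
In this proof, integrals in $y$ and the $L_2$-norm $\|\cdot\|$ are taken over $(0,\infty)$. We multiply the equation by $-\Lambda v$, and use \eqref{id} and $v=3\Lambda v+3yv'/4$. This gives
\[
\frac1{24}\|v''\|^2+\int(1+3Z)|\Lambda v|^2\,\rd y=\int\Big(\rho-\frac34Zyv'\Big)\Lambda v\,\rd y\ .
\]
With $R:=\|(1+3Z)^{-1/2}(\rho-3Zyv'/4)\|$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{R}
\|\Lambda v\|\le R\ ,\qquad\|v''\|\le\sqrt6\,R\ .
\end{equation}
Now $|v'(y)|^2\le y\|v''\|^2$, and $Z^2/(1+3Z)$ increases with $Z$. Therefore
\[
R\le\|\rho\|+\kappa R\ ,\qquad\kappa^2:=\frac{27}8\int\frac{V_*^2\,y^3}{1+3V_*}\,\rd y\ .
\]
For every real $t$, the Cauchy--Schwarz inequality gives $(1+3V_*)^{-1}\le(1-t)^2+t^2/(3V_*)$. We take $t=3\sigma/4$, write $\ell:=0.0365(9+25\sigma)$, and use $\sigma$ as the variable of integration:
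\[
\kappa^2\le\frac{27}{16\cdot0.34^2}\int_0^1\sigma(1-\sigma)\Big[\Big(1-\frac{3\sigma}4\Big)^2\ell^2+\frac3{16}\ell\Big]\rd\sigma\le14.6\,(0.03492+0.02453)<0.868\ .
\]
Hence $\kappa<0.932$ and $R\le R_0$.

By \eqref{R}, the square of the integral in \eqref{tay} is at most $(7/432)y^3\cdot6R^2$. Taking norms in $L_2(0,2)$ in \eqref{tay}, we obtain
\[
|v(0)|\le\frac3{\sqrt2}\Big(1+\sqrt{7/18}\Big)R\le3.45\,R\ .
\]
Also $|v(y)-v(0)|\le y^{3/2}\|v''\|/\sqrt3\le\sqrt2\,y^{3/2}R$ for all $y\ge0$. This proves the first bound in \eqref{vpt}. It also gives $\|Zv\|\le CR$, so $\|v\|_\cX\le CR_0$ by Lemma~\ref{iso}.

Finally, $(y^{-4/3}v)'=-4y^{-7/3}\Lambda v$. The integral of its absolute value over $(2,\infty)$ is at most $4\sqrt{3/11}\,2^{-11/6}R\le0.59\,R$. As $2^{-4/3}|v(2)|\le2^{-4/3}\cdot7.45\,R\le2.96\,R$, the limit exists and the second bound holds.
\end{proof}

We now define the approximate profile. Write $y=\frac{10}3\tan\vartheta$ with $|\vartheta|<\pi/2$, and
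\[
s:=\frac1{1+0.09\,y^2}=\cos^2\vartheta\ ,\qquad\mathsf T_k:=\cos(2k\vartheta)\ .
\]
Thus $\mathsf T_k=\mathsf T_{-k}$ is the Chebyshev polynomial of degree $|k|$ in $2s-1$. Let $P$ and $Q$ be the polynomials in $s$ whose coefficients in the basis $(\mathsf T_k)_{k\ge0}$ are listed in Table~\ref{tab}, and set
\[
G:=s^{-2/3}P\ ,\qquad r:=\mathcal AG+G^{-2}\ .
\]
The polynomial $Q$ approximates $sP^{-2}$ and serves only to estimate $r$.

\begin{table}[ht]
\small
\[
\begin{array}{r|rr|rrrr}
k&P&Q&D&E&P^2&P^2Q-s\\ \hline
0&2879855&178766.7&13809.1&178766.6&9680356.7&-0.5\\
1&-1665141&276559.5&-86984.5&276557.7&-9541532.2&-1.3\\
2&-29606.7&143334.0&-142136.5&143333.2&1210349.3&-1.9\\
3&3309.5&65073.1&-67627.2&65071.9&70569.3&0.9\\
4&-1324.4&27545.2&-14124.1&27544.2&-12559.8&0.4\\
5&-86.38&11200.5&-10879.7&11200.1&1456.7&-0.9\\
6&92.85&4426.4&-4488.2&4426.4&804.3&0.0\\
7&-48.833&1713.6&-291.2&1713.5&-455.0&-0.9\\
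8&10.387&653.5&-1080.6&653.4&137.5&-0.2\\
9&0.937&246.0&-65.3&246.1&-5.6&-0.3\\
10&-2.713&91.7&-3.2&91.9&-20.4&-0.3\\
11&1.615&33.9&-139.3&34.2&14.9&0.1\\
12&-0.601&12.4&76.6&12.9&-6.3&-0.2\\
13&0.117&4.5&-45.9&5.1&1.6&0.0\\
14&0&1.6&-7.9&6.9&-0.2&-0.3\\
15&0&0.6&34.3&-15.1&0.0&0.3\\
16&0&0.2&0&-8.6&0.0&0.2
\end{array}
\]
\caption{Coefficients of $\mathsf T_k$, in units of $10^{-6}$. The columns $P$ and $Q$ are exact and define these polynomials. The other columns are computed from them as explained in the proof of Lemma~\ref{app}, and are displayed with an error of at most $0.1$ units. For $k\ge17$, the coefficients of $P$, $Q$, $D$, and $E$ vanish, and the absolute values of those of $P^2Q-s$ add up to less than one unit.}\label{tab}
\end{table}

\begin{lemma}\label{app}
We have $\|r\|_{L_2(0,\infty)}\le1.7\cdot10^{-4}$ and
\begin{equation}\label{Glow}
G\ge1.187\,\frac{1+0.34\,y^2}{(1+0.09\,y^2)^{1/3}}\ .
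\end{equation}
Moreover, $G(0)\in(1.187,1.188)$ and $\lim_{y\to\infty}y^{-4/3}G(y)\in(0.905,0.907)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Size of $G$.} Summing the coefficients of $P$ without and with alternating signs gives
\[
P|_{s=1}=1.187059779\ ,\qquad P|_{s=0}=4.510987867\ .
\]
The last two assertions follow, the limit being $0.09^{2/3}P|_{s=0}$.

The affine function of $s$ which agrees with $\mathsf T_k$ at $s=0$ and $s=1$ is $\mathsf T_0$ for even $k$ and $\mathsf T_1$ for odd $k$. Writing the difference of cosines as a product of sines, we see that it differs from $\mathsf T_k$ by at most $(k^2/2)\sin^22\vartheta$. Also $\mathsf T_2-\mathsf T_0=-2\sin^22\vartheta$. The coefficients $P_k$ of $P$ satisfy
\[
-2P_2>0.059\ ,\qquad\sum_{k\ge3}\frac{k^2}2|P_k|<0.031\ .
\]
So $P$ lies above its chord on $[0,1]$. Therefore
\[
P\ge1.187\,\frac{34-25s}9=1.187\,s\,(1+0.34\,y^2)\ ,
\]
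which is \eqref{Glow}.

\smallskip
\noindent\textbf{Step 2: The residual.} The function $s^{-2/3}\mathsf T_k$ is the real part of
\[
(1-0.3\,\mathrm iy)^{2/3-k}(1+0.3\,\mathrm iy)^{2/3+k}\ .
\]
By Leibniz' rule,
\[
\big(s^{-2/3}\mathsf T_k\big)''''=\frac{s^{4/3}}{10^4}\sum_{j=0}^4\binom4j\prod_{n=0}^{3-j}(3k-2+3n)\prod_{n=0}^{j-1}(3k+2-3n)\ \mathsf T_{k+2-j}\ .
\]
This determines a polynomial $D$ of degree $15$ with $G''''=s^{4/3}D$. Since $y\partial_y=-2s(1-s)\partial_s$, we also have $\Lambda G=s^{1/3}\big(P/3+(1-s)\partial_sP/2\big)$. Hence
\begin{equation}\label{rform}
r=s^{1/3}\Big(\frac s{P^2}-E\Big)\ ,\qquad E:=\frac P3+\frac{1-s}2\,\partial_sP-sD\ .
\end{equation}
The coefficients of $E$, $P^2$, and $P^2Q-s$ are rational numbers. They are obtained from the rules $2s=\mathsf T_0+\mathsf T_1$, $2\mathsf T_j\mathsf T_k=\mathsf T_{j+k}+\mathsf T_{j-k}$, and
\[
(1-s)\partial_s\mathsf T_k=-k\mathsf T_k+2k\Big(\mathsf T_{k-1}-\mathsf T_{k-2}+\dots+\frac{(-1)^{k-1}}2\mathsf T_0\Big)\ ,
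\]
and are listed in Table~\ref{tab}. We use $|\mathsf T_k|\le1$ and add up absolute values of coefficients, allowing $0.1$ units for each of the $17$ displayed entries. This gives
\[
|E-Q|\le(37.0+1.7)\cdot10^{-6}\ ,\qquad|P^2Q-s|\le(8.7+1.7+1)\cdot10^{-6}\ .
\]
As $P^2\ge1.4$, it follows that $|r|\le48\cdot10^{-6}s^{1/3}$. Finally, in terms of Euler's Beta function,
\[
\int_0^\infty s^{2/3}\,\rd y=\frac53\,\mathrm B\Big(\frac12,\frac16\Big)<12.2<3.5^2\ ,
\]
and the bound on $r$ follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T1} and Proposition~\ref{Fprop}}

\noindent\textbf{Step 1: Existence.} Since $(1+0.09\,y^2)\sigma=(9+25\sigma)/34$ and $2(0.988\cdot1.187)^{-3}<1.241=34\cdot0.0365$, the bound \eqref{Glow} implies
\begin{equation}\label{GV}
2(0.988\,G)^{-3}\le V_*\ .
\end{equation}
Consider the truncated nonlinearity
\[
\mathcal T(v):=G^{-2}-\max\{G+v,\,0.988\,G\}^{-2}\ .
\]
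At each point it is non-decreasing in $v$ and vanishes for $v=0$. By \eqref{GV}, its Lipschitz constant is at most $V_*$. Thus $\mathcal T(v)=Z_vv$ with $0\le Z_v\le V_*$.

A bounded subset of $\cX$ is relatively compact for locally uniform convergence, and its elements satisfy $V_*|v|\le C\langle y\rangle^{-5/2}$. So $\mathcal T:\cX\to L_2(\R)$ is continuous and compact. If
\[
v=\nu\,\mathcal A^{-1}\big(\mathcal T(v)-r\big)\quad\text{for some }\nu\in[0,1]\ ,
\]
then Lemma~\ref{apr}, with $Z=\nu Z_v$ and $\rho=\nu r$, bounds $\|v\|_\cX$ independently of $\nu$. The Leray--Schauder theorem \cite[Theorem~11.3]{GT01} provides $v\in\cX$ with $\mathcal Av=\mathcal T(v)-r$. By Lemma~\ref{app}, this function satisfies \eqref{vpt} with $R_0\le2.55\cdot10^{-3}$.

\smallskip
\noindent\textbf{Step 2: Removal of the truncation.} For $t\ge0$,
\[
(1+0.34\,t)^3-0.4\,t^2(1+0.09\,t)=1+t\big(1.02-0.0532\,t+0.003304\,t^2\big)>0\ .
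\]
So \eqref{Glow} gives $G\ge0.87\,|y|^{4/3}$. With $(1+0.09\,y^2)^{-1/3}\ge1-0.03\,y^2$, it also gives $G\ge1.187+0.3\,y^2$ for $|y|\le2$. We compare these bounds with \eqref{vpt}, using $|y|^{3/2}\le(1+3y^2)/4$, and find
\[
|v|\le4.1\,R_0\,G\le0.011\,G\ \text{ in }\R\ .
\]
Hence $F:=G+v\ge0.989\,G$, the truncation is inactive, and $F$ solves \eqref{prof}. By \eqref{GV}, $2F^{-3}\le V_*$. Lemma~\ref{apr} shows that $c_*$ exists, and that $F(0)$ and $c_*$ differ by less than $0.01$ from the corresponding values for $G$ in Lemma~\ref{app}.

\smallskip
\noindent\textbf{Step 3: Estimates of the derivatives.} The functions $G''$, $G^{-2}$, and $r$ belong to $H^k(\R)$ for all $k$, see \eqref{rform}. Suppose that $F''\in H^k(\R)$, which is true for $k=2$. Since $F\ge c\langle y\rangle^{4/3}$ and $|F'|\le C\langle y\rangle^{1/2}$, we have $F^{-2}\in H^{k+2}(\R)$. Lemma~\ref{iso}, applied to $\mathcal Av=G^{-2}-F^{-2}-r$, gives $F''\in H^{k+3}(\R)$. So $F$ is smooth, and $F^{(k)}$ is bounded for every $k\ge2$.

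We claim that, for every $m\ge0$,
\[
|F^{(k)}|\le C_{k,m}\langle y\rangle^{4/3-\min\{k,m\}}\quad\text{for all }k\ge0\ .
\]
This is known for $m=0$. Assume it for some $m$, and let $k\ge m$. Differentiating \eqref{prof} $k$ times gives
\[
yF^{(k+1)}=\Big(\frac43-k\Big)F^{(k)}-4F^{(k+4)}-4\big(F^{-2}\big)^{(k)}\ .
\]
The first two terms on the right are $O(\langle y\rangle^{4/3-m})$, and the last one is $O(\langle y\rangle^{-8/3-m})$ by the chain rule. This proves the claim for $m+1$. Taking $m=k$ completes the proof of Theorem~\ref{T1} and Proposition~\ref{Fprop}.\qed

\end{document}
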